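\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}

\begin{document}

\title{\textbf{\large THE STRONG MONODROMY CONJECTURE FOR IDEALS OF COMPLEXITY TWO}}
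\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Van Proeyen and Veys showed that the poles of the topological zeta function of an ideal in two variables yield eigenvalues of Verdier monodromy. We treat ideals in any number $n$ of variables that are stable under a diagonal torus of dimension $n-2$, with no condition on their singularities. We prove that the poles of the topological zeta function, and the real parts of the poles of the Igusa zeta function over any $p$-adic field, are roots of the Bernstein--Sato polynomial of the ideal. We also obtain the multivariable topological conjecture for tuples with the same symmetry.
\end{abstract}

\begin{center}\footnotesize
\emph{2020 Mathematics Subject Classification.} 14F10, 11S40, 14E30, 32S40.
\end{center}

\section{Introduction}

The poles of the zeta functions of an ideal are expected to be detected by its monodromy and, more precisely, by its Bernstein--Sato polynomial. Van Proeyen and Veys \cite{VV} proved the first statement for all ideals in dimension two. In this paper we prove the second, stronger statement in arbitrary dimension, for all ideals that are two-dimensional modulo the action of a torus.

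\medskip
Let $\I=(f_1,\dots,f_r)$ be a nonzero ideal of $\C[x_1,\dots,x_n]$ vanishing at the origin, and let $\psi:\tilde X\to\A^n$ be a principalization. Write $\sum_{i\in J}N_iE_i$ for the divisor of $\psi^*\I$ and $\sum_{i\in J}(\nu_i-1)E_i$ for the relative canonical divisor. For $I\subset J$ let $E_I^\circ$ be the set of points lying on exactly the $E_i$ with $i\in I$. The local \emph{topological zeta function} is
\[
Z_{top,\I}(s)=\sum_{I\subset J}\chi\big(E_I^\circ\cap\psi^{-1}\{0\}\big)\prod_{i\in I}\frac1{\nu_i+sN_i}.
\]
If the $f_j$ have coefficients in a $p$-adic field $K$, and $\Phi$ is a locally constant function with compact support on $K^n$, the \emph{Igusa zeta function} is the meromorphic continuation of
\[
Z_{\I,\Phi}(s)=\int_{K^n}\Phi(x)\,\max_j|f_j(x)|^s\,|dx|.
\]
We denote by $b_{\I,x}(s)$ the local Bernstein--Sato polynomial of Budur, Musta\c t\u a and Saito \cite{BMS}, normalized so that the maximal ideal gives $s+n$. The conjectures of Igusa and of Denef and Loeser \cite{DL} take the following form for ideals.

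\begin{description}
\item[Conjecture 1.] Every pole of $Z_{top,\I}(s)$ is a root of $b_{\I,0}(s)$. The real part of every pole of $Z_{\I,\Phi}(s)$ is a root of some $b_{\I,x}(s)$.
\item[Conjecture 2.] For each such pole or real part $\sigma$, the number $e^{2\pi i\sigma}$ is an eigenvalue of the Verdier monodromy of $\I$.
\end{description}

The first implies the second by \cite[Corollary 2.8]{BMS}.

For one polynomial, Conjecture 1 is known for plane curves \cite{Lo} (see also \cite{Bl}, and \cite{Ta} for tuples) and for hyperplane arrangements \cite{DY}. It is also known for homogeneous polynomials in three variables whose reduced projective curve has quasi-homogeneous singularities \cite{BV} (see also \cite{Sa}). Conjecture 2 for homogeneous polynomials in three variables is treated in \cite{RV,ACLM}. Special kinds of poles in arbitrary dimension are handled in \cite{BSZ,Es}. For non-principal ideals, Conjecture 1 holds in the monomial case \cite{HMY}, and Conjecture 2 holds for $n=2$ \cite{VV} and for certain monomial curves \cite{MVV}. Musta\c t\u a \cite{Mu} reduced the case of ideals to that of one polynomial, at the cost of adding variables.

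\medskip
We say that $\I$ has \emph{complexity at most two} if it is stable under a subtorus $T\subset\Gm^n$ of dimension $n-2$. Equivalently, there are $e,e'\in\Z^n$ such that $\I$ is generated by polynomials of the form
\[
x^{c}\,g(x^{e},x^{e'}),
\]
where the exponent $c$ and the Laurent polynomial $g$ may vary with the generator. For $n=2$ this is no restriction. Our main result, Theorem \ref{main}, is that \emph{Conjecture 1 holds for all ideals of complexity at most two, for every $n$ and every $p$-adic field}. No non-degeneracy or good reduction is assumed. Theorem \ref{tuples} is the analogue for tuples. We do not treat the orders of the poles or the motivic zeta function, and we do not prove the conjecture in higher complexity.

\medskip
The proof does not compute residues. If $\sigma$ is not a root, we convert the functional equation into a statement about logarithmic forms on a log canonical model of the blow-up of $\I$. From it we obtain local vector fields that rescale $f^\sigma dx$, where $f$ is a local generator of $\I$. These rule out a pole.

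Several ingredients have precedents. Log canonical models entered the subject in \cite{Ve}. Vanishing theorems were used to detect residue classes in \cite{EV}. Budur, Shi and Zuo \cite{BSZ} applied logarithmic Akizuki--Nakano vanishing on the log canonical model to produce roots; Proposition \ref{nonzero} is a version of their Theorem 1.3 in our setting. The relation between roots and logarithmic derivations appears in \cite{BV}. Studying a pole through the support and the symmetries of the polar distribution goes back to \cite{Ig,KSZ}.

\medskip
In \S2 we move the functional equation to charts of the blow-up, and in \S3 to the log canonical model. The vector fields are constructed in \S4. We prove the conjectures in \S5 and give examples in \S6.

\section{The functional equation on the blow-up}

We fix a finite extension $K$ of $\Q_p$, with residue field of $q$ elements, and an embedding $K\subset\C$. Bernstein--Sato polynomials, log canonical models and algebraic de Rham cohomology commute with field extension, so we may quote results over $\C$.

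Let $n\ge2$ and let $T\subset\Gm^n$ be a subtorus of dimension $n-2$, with Lie algebra $\ft$. \emph{Homogeneous} means semi-invariant under $T$, and the \emph{degree} is the corresponding character. For a possibly multivalued top form $\omega$ and a vector field $v$, the divergence is defined by $L_v\omega=(\dv_\omega v)\,\omega$. The divisor of a function or form $h$ is written $(h)$.

\begin{definition}
Let $U\subset\A^n$ be the complement of the zero set of a nonzero homogeneous polynomial. A \emph{chart} $(B,f,\Delta,\omega)$ on $U$ consists of the following data.
\begin{itemize}
\item $B=\Spec R$, where $R\subset K[U]$ is a finitely generated $T$-stable subalgebra containing $x_1,\dots,x_n$.
\item A homogeneous $f\in R$ with $R[1/f]=K[U]$.
\item The divisor $\Delta\subset U$ of a product $x_\Delta$ of distinct coordinates, possibly empty. We put $U^\circ=U\setminus\Delta$.
\item A form $\omega=\mu\,dx$, where $\mu$ is a product of rational powers of units of $K[U]$.
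\end{itemize}
The chart \emph{satisfies} (E) if there are a polynomial $b(s)$ with $b(0)\ne0$, a closed embedding of $B$ in an affine space $P$, and differential operators
\[
Q:K[P]\to R[s],\qquad \xi:K[P]\to \mathrm{Der}_U(-\log\Delta)[s],
\]
such that
\begin{equation}\label{E}
b(s)\varphi-f\,Q(\varphi)=\dv_{f^s\omega}\xi(\varphi)\qquad\text{for all }\varphi\in K[P].\tag{E}
\end{equation}
\end{definition}

Here a differential operator with values in a $K[P]$-module is a finite sum $\varphi\mapsto\sum_c(\partial^c\varphi)\,n_c$ with the $n_c$ in that module. Such operators extend to localizations, and they can be composed with ring homomorphisms. Hence (E) does not depend on the embedding, and it passes to the charts $B_g=\Spec R[1/g]$ for homogeneous $g\ne0$. It is also preserved when $\omega$ is multiplied by $g^\beta$, with $g$ a unit of $R$ and $\beta\in\Q$: one conjugates $Q$ and $\xi$ by $g^\beta$.

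\begin{lemma}\label{start}
Let $\I=(f_1,\dots,f_r)$ with the $f_j$ nonzero and homogeneous. Let $X=\{g\ne0\}\subset\A^n$ with $g$ homogeneous. Suppose that $\sigma\in\Q$ is not a root of the Bernstein--Sato polynomial $b_\I$ of $\I$ on $X$. Then the chart
\[
R=K[X][f_2/f_1,\dots,f_r/f_1],\quad f=f_1,\quad\Delta=\emptyset,\quad\omega=f_1^\sigma dx
\]
satisfies \textup{(E)}.
\end{lemma}

\begin{proof}
Use coordinates $(x,\tau)$ on $X\times\A^r$. Let $V^1$ be the span over $\DD_X$ of the operators $\tau^a\partial_\tau^c$ with $|a|>|c|$. By the description of $b_\I$ in \cite[\S2]{BMS}, there is an $S\in V^1$ such that $b_\I(-\sum_j\partial_{\tau_j}\tau_j)-S$ annihilates the delta function of the graph of $(f_1,\dots,f_r)$. So this operator lies in the left ideal generated by the $\tau_j-f_j$ and the $\partial_{x_k}+\sum_j(\partial_{x_k}f_j)\partial_{\tau_j}$.

Transposing and restricting to the graph, we get differential operators $L_k$ such that
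\[
\Big(b_\I\big(\textstyle\sum_j\tau_j\partial_{\tau_j}\big)\Psi-S^*\Psi\Big)\Big|_{\rm graph}
=\sum_k\partial_{x_k}\big((L_k\Psi)|_{\rm graph}\big)
\]
identically in $\Psi$, with $S^*\in V^1$. Take $\Psi=\tau_1^{s+\sigma}\varphi(x,w)$, where $w_j=\tau_j/\tau_1$ for $j\ge2$. The Euler operator multiplies $\Psi$ by $s+\sigma$. Moreover $S^*\Psi=\tau_1^{s+\sigma+1}Q(\varphi)$, where the operator $Q$ has coefficients in $K[X][w,\tau_1,s]$. Dividing by $f_1^{s+\sigma}$ gives (E) with $b(s)=b_\I(s+\sigma)$.
\end{proof}

The divisor $\Delta$ is needed for the following operation. We call two coordinates $x_i,x_j$ \emph{twins} if both hyperplanes $x_i=0$ and $x_j=0$ meet $U^\circ$, and $T$ contains the one-parameter group $\lambda$ with weight $1$ on $x_i$, weight $-1$ on $x_j$ and weight $0$ on the other coordinates.

\begin{lemma}\label{twins}
Let $x_i,x_j$ be twins in a chart satisfying \textup{(E)}, and put $u=x_ix_j$. Then all units of $K[U^\circ]$ are $\lambda$-invariant, and
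\[
B_1=\Spec R^\lambda,\quad f,\quad\Delta_1=\Delta\cup\{u=0\},\quad
\omega_1=\mu\,du\wedge\bigwedge_{k\ne i,j}dx_k
\]
is a chart for $T/\lambda\subset\Gm^{n-1}$ that satisfies \textup{(E)}.
\end{lemma}

\begin{proof}
The units are products of powers of homogeneous polynomials that are divisible by neither $x_i$ nor $x_j$. Such polynomials have $\lambda$-weight zero. It follows that the data form a chart.

Choose the embedding $B\subset P$ equivariant, and replace $Q$ and $\xi$ by their components of $\lambda$-weight zero. Then (E) still holds. For $\varphi\in K[P]^\lambda$ we have $Q(\varphi)\in R^\lambda[s]$ and
\[
\xi(\varphi)=a_ix_i\partial_{x_i}+a_jx_j\partial_{x_j}+\sum_{k\neq i,j}a_k\partial_{x_k}
\]
with $\lambda$-invariant coefficients. This field descends to $(a_i+a_j)u\partial_u+\sum a_k\partial_{x_k}$, which is tangent to $\Delta_1$ and has the same divergence. Finally compose with a surjection from a polynomial ring onto $K[P]^\lambda$.
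\end{proof}

\section{The log canonical model}

Fix a chart satisfying (E). Take an equivariant projective resolution $W_0\to B$ that is an isomorphism over $U$, such that the support $D_0$ of $(fx_\Delta)$ has simple normal crossings. For small rational $\epsilon>0$, the pair $(W_0,D_0-\epsilon(fx_\Delta))$ is klt, and its log canonical divisor is $\Q$-linearly equivalent to $K_{W_0}+D_0$. By \cite[Theorem 1.2]{BCHM}, the pair $(W_0,D_0)$ therefore has a log canonical model $(Y,D_Y)$ over $B$.

The morphism $Y\to B$ is projective, equivariant, and an isomorphism over $U$, and $Y$ is covered by $T$-stable affine open sets. The divisor $D_Y$ is the support of $(fx_\Delta)$, the pair $(Y,D_Y)$ is log canonical, and
\[
L=(dx)+D_Y
\]
is $\Q$-Cartier and ample over $B$. Since $Y\setminus D_Y$ is smooth, $(Y,D_Y-\epsilon(fx_\Delta))$ is klt. So $Y$ has rational singularities and is Cohen--Macaulay \cite[Theorem 5.22]{KM}.

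Let $\rho:W\to Y$ be an equivariant log resolution, obtained by blowing up centres over the locus where $(Y,D_Y)$ does not have simple normal crossings \cite{BM}. Let $D$ be the reduced inverse image of $D_Y$, and let $\pi:W\to P$ be the induced map. There is an effective $\rho$-exceptional divisor $\Theta$ such that $-\Theta$ is $\rho$-ample. For small rational $\delta>0$, the divisor $A=\rho^*L-\delta\Theta$ is $\pi$-ample and $\lceil A\rceil=\lceil\rho^*L\rceil$. We put
\[
M=\OO_W(-\lceil A\rceil).
\]
By log canonicity, $dx$ is a section of $\Omega^n_W(\log D)\otimes M$. It generates this sheaf over $U$ and over the generic point of every prime divisor of $Y$.

\begin{lemma}\label{H1}
We have $R^1\rho_*M=0$.
\end{lemma}

\begin{proof}
Locally on $Y$, let $\tilde Y\to Y$ be the index one cover of $L$. It is \'etale in codimension one, so $\tilde Y$ carries a klt boundary and has rational singularities \cite[5.20, 5.22]{KM}. The normalization $\tilde W$ of $W$ in this cover is branched only along $D$, so it has rational singularities too. Hence $\OO_{\tilde W}$ has no higher direct images on $\tilde Y$. Finally $M=\OO_W(\lfloor-\rho^*L\rfloor)$ is a direct summand of the direct image of $\OO_{\tilde W}$ on $W$.
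\end{proof}

We use the following form of logarithmic Akizuki--Nakano vanishing.

\begin{theorem}[{\cite[\S2.1]{AMPW}}]\label{AN}
Let $V$ be smooth, $\pi:V\to S$ projective, and $D$ a simple normal crossings divisor on $V$. Let $A$ be a $\pi$-ample $\Q$-divisor whose fractional part is supported on $D$. Then
\[
R^i\pi_*\big(\Omega^j_V(\log D)(\lceil A\rceil-D)\big)=0\qquad\text{for }i+j>\dim V.
\]
If $S$ is a point, then by Serre duality $H^i(V,\Omega^j_V(\log D)(-\lceil A\rceil))=0$ for $i+j<\dim V$.
\end{theorem}

In the rest of this section we work over $\C$. Give $M[s]$ the logarithmic connection $\nabla=d+\dlog\mu+s\dlog f$, and consider the complex
\[
\CC=\Omega_W^\bullet(\log D)\otimes M\otimes\pi^*\DD_P\,[s].
\]
Its sections are differential operators from $\OO_P$ to $M[s]$-valued logarithmic forms, and its differential is composition with $\nabla$. For $c\in\C$ put $\CC_c=\CC/(s-c)\CC$.

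\begin{proposition}\label{exact}
The operator $\theta:\varphi\mapsto(b(s)\varphi-fQ(\varphi))\,dx$ has class zero in $\HH^n(W,\CC)$, and hence in $\HH^n(W,\CC_0)$.
\end{proposition}

\begin{proof}
We first show that $\HH^n(W,\CC)$ has no $\C[s]$-torsion. It suffices to prove that $\HH^{n-1}(W,\CC_c)=0$ for all $c$.

For $s=c$, the complex $\Omega_W^\bullet(\log D)\otimes M\otimes\DD_W$ is \'etale locally the Koszul complex of operators whose symbols are those of $y_1\partial_1,\dots,y_k\partial_k,\partial_{k+1},\dots,\partial_n$, where $D=\{y_1\cdots y_k=0\}$. These symbols form a regular sequence. So the complex, shifted by $n$, is a locally free resolution of a holonomic right $\DD_W$-module $\mathcal M$, and $R\pi_*\CC_c[n]=\pi_+\mathcal M$.

Dualizing term by term, we see that the dual of $\mathcal M$ is resolved by the same complex with $M$ replaced by $M^{-1}(-D)=\OO_W(\lceil A\rceil-D)$. By Theorem \ref{AN} and the projection formula, the direct image of this dual lies in degrees $\le0$. Duality commutes with proper direct images and is exact on holonomic modules \cite[\S\S2.6, 2.7, 3.2]{HTT}. So $\pi_+\mathcal M$ lies in degrees $\ge0$, as required.

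Next we show that the class of $\theta$ is torsion. By (E), over $U$ the operator $\theta$ is the differential of $\varphi\mapsto\iota_{\xi(\varphi)}dx$. This is a section of $\CC^{n-1}$ over $U$, because $\xi(\varphi)$ is tangent to $\Delta$. So $\theta$ becomes exact when $M$ is replaced by $f^{-k}M$ for large $k$.

We pass from $M$ to $f^{-k}M$ by adding one component $E$ of $\{f=0\}$ at a time. On each of the resulting quotient complexes, Cartan's formula for the normal Euler field of $E$ shows that the residue of $\nabla$ along $E$ is homotopic to zero. This residue is $s\ord_Ef$ plus a constant, with $\ord_E f>0$. So all the quotients have torsion hypercohomology, and the class of $\theta$ is torsion.
\end{proof}

For a prime divisor $E$ of $Y$ we put $a(E)=1+\ord_E\omega\in\Q$. If $E$ meets $U$, then $a(E)=1$.

\begin{proposition}\label{nonzero}
We have $a(E)\ne0$ for every prime divisor $E$ of $Y$.
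\end{proposition}

\begin{proof}
Suppose that $a(E)=0$, so that $f$ vanishes on $E$. Let $G\subset W$ be the strict transform of $E$, and put $D'=(D-G)|_G$. For $s=0$ the residue of $\nabla$ along $G$ is $a(E)=0$. So the Poincar\'e residue is a morphism of complexes
\[
\CC_0\longrightarrow\Omega^{\bullet-1}_G(\log D')\otimes M\otimes\pi^*\DD_P .
\]
It sends $\theta$ to $b(0)\,\eta\otimes1$, where $\eta\ne0$ is the residue of $dx$. By Proposition \ref{exact}, the class of $\eta\otimes1$ vanishes.

Shrink $P$ so that $Z=\pi(G)$ is a coordinate subspace in \'etale coordinates, with coordinates $z_1,\dots,z_e$, and so that $G$ and all strata of $D'$ are smooth over $Z$. The operators involving only the $\partial_{z_i}$ form a direct summand of the last complex. Filtering by the order of the operators gives Koszul complexes. Hence this summand is quasi-isomorphic to its subcomplex
\[
dz_1\wedge\dots\wedge dz_e\wedge\Omega^{\bullet}_{G/Z}(\log D')\otimes M.
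\]
It follows that on a general fibre $V$ of $G\to Z$, of dimension $m$, the nonzero form $\eta/dz$ has class zero in $\HH^m(V,\Omega_V^\bullet(\log D')\otimes M)$.

The coefficient of $G$ in $A$ is an integer. So $A|_V$ is represented by an ample $\Q$-divisor with fractional part on $D'$. By Theorem \ref{AN}, the terms of total degree $m-1$ in the Hodge to de Rham spectral sequence on $V$ vanish. Thus $H^0(V,\Omega^m_V(\log D')\otimes M)$ injects into $\HH^m$, a contradiction.
\end{proof}

\section{Invariant vector fields}

We return to the field $K$. In this section we assume that \emph{the chart satisfies \textup{(E)}, that $\omega$ has degree zero, and that there are no twins}.

A rational vector field is \emph{admissible} along a prime divisor $E$ of $Y$ if it is regular at the generic point of $E$, and moreover tangent to $E$ when $E\subset D_Y$. If $v$ is admissible along all divisors of an open set, then $v$, $\dv_\omega v$ and $v(h)/h$ are regular there for every unit $h$ of $K[U^\circ]$. For invariant fields only the $T$-stable divisors impose conditions.

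Let $F=K(x)^T$, a field of transcendence degree two. Choose monomials $t_1,\dots,t_{n-2}$ whose degrees form a basis of the character lattice. Then $K(x)=F(t)$, and
\[
\omega=\omega_F\wedge\dlog t_1\wedge\dots\wedge\dlog t_{n-2}
\]
for a multivalued two-form $\omega_F$ of $F$. An invariant vector field is the sum of a derivation of $F$ and an element of $F\otimes\ft$. The elements of $F\otimes\ft$ have divergence zero.

Let $E$ be a $T$-stable prime divisor of $Y$. The order along $E$ of a sum of homogeneous functions of distinct degrees is the minimum of their orders. If $\ord_E$ were trivial on $F$, the formula for $\omega$ would give $a(E)=0$, contrary to Proposition \ref{nonzero}. So $\ord_E|_F=m_E\ord_{c(E)}$, where $c(E)$ is a divisorial valuation of $F$ and $m_E\ge1$.

Choose a uniformizer $u\in F$ of $c(E)$ and a unit $z\in F$ with transcendental residue. The fields $u\partial_u,\partial_z,t_i\partial_{t_i}$ and the dual forms $\dlog u,dz,\dlog t_i$ are all logarithmic along $E$. So they are bases of the logarithmic fields and forms there. This has three consequences.
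\begin{itemize}
\item Whether an invariant field is logarithmic along $E$ depends only on $c(E)$.
\item We have $a(E)=m_E\,a(c(E))$, where $a(c)=1+\ord_c\omega_F$. The same rule holds for any invariant multivalued top form.
\item The functions $t_i^{m_E}u^{-\ord_Et_i}$ are homogeneous units at $E$ with independent degrees. So $T$ has finite stabilizers at the general point of $E$.
\end{itemize}

\begin{lemma}\label{sep}
If $E\ne E'$ are $T$-stable prime divisors of $Y$ with $c(E)=c(E')$, then one of them lies in $D_Y$.
\end{lemma}

\begin{proof}
Otherwise both are divisors of $\A^n$ meeting $U^\circ$. Then $a(E)=a(E')=1$, so $m_E=m_{E'}$, and $\ord_E=\ord_{E'}$ on $F$.

Invariant monomials generate $F$. So a $T$-stable divisor meeting $U$ is a coordinate hyperplane exactly when some invariant monomial has nonzero order along it. Hence both divisors are coordinate hyperplanes, or neither is. In the second case, an equation of $E$ divided by one of its monomials lies in $F$ and has different orders along $E$ and $E'$. In the first case, the two coordinates have equal exponents in every invariant monomial, so they are twins. Both cases are impossible.
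\end{proof}

Let $Z\subset D_Y$ be an irreducible $T$-stable subvariety. The local ring $F\cap\OO_{Y,Z}$ has residue field $K(Z)^T$, because homogeneous functions lift. Suppose that $K(Z)^T$ is transcendental over $K$, and choose $z\in F\cap\OO_{Y,Z}$ with transcendental residue. Let $k$ be the algebraic closure of $K(z)$ in $F$, and $C$ the smooth projective curve over $k$ with function field $F$.

For each $T$-stable $E\supset Z$, the valuation $c(E)$ is a closed point of $C$. We call it a \emph{boundary point} if it arises from some $E\supset Z$ contained in $D_Y$. Otherwise $E$ is unique by Lemma \ref{sep}, and we put $m_c=m_E$. A point is \emph{special} if it is a boundary point or if $m_c>1$.

\begin{lemma}\label{curve}
In this situation one of the following holds.
\begin{enumerate}
\item[(i)] All $T$-stable $E\supset Z$ give the same point $c$, and $F\cap\OO_{Y,Z}=\OO_{C,c}$.
\item[(ii)] Every closed point of $C$ arises, $C$ has genus zero, and there are at most two special points over $\bar k$.
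\end{enumerate}
\end{lemma}

\begin{proof}
The local ring $F\cap\OO_{Y,Z}$ is the intersection of the rings $\OO_{C,c(E)}$. If some point of $C$ does not arise, this ring contains the coordinate ring of an affine open part of $C$. It is then a local ring of $C$, and we are in case (i). So assume that all points arise.

Let $\Omega$ be a homogeneous generator of $l(K_Y+D_Y)$ on a $T$-stable affine open set $Y'$ meeting $Z$. A primitive cocharacter $\gamma$ that is nonnegative on the degrees of $K[Y']$ defines a divisorial valuation, trivial on $F$ and centred on $Y'$. Its log discrepancy for $(Y,D_Y)$ is $\langle\gamma,\deg\Omega\rangle/l$, so this number is nonnegative. By duality of cones there are $j\ge1$ and a nonzero $h\in K[Y']$ of degree $j\deg\Omega$.

The multivalued top form $(\Omega^j/h)^{1/jl}$ is invariant. Its order along $E\supset Z$ is at most $-1$ if $E\subset D_Y$, and at most $0$ otherwise. Dividing by $dz\wedge\dlog t$ gives a multivalued one-form on $C$. Its order is at most $-1$ at boundary points and at most $1/m_c-1$ elsewhere. Counting over $\bar k$, we get
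\[
2g(C)-2+\#\{\text{boundary points}\}+\sum_{\text{other }c}(1-1/m_c)\le0 .
\]
There is at least one boundary point, so $g(C)=0$. If there are more than two special points, they consist of one boundary point $c_0$ and two points with $m_c=2$. Now $a(c)=1/m_c$ at non-boundary points and $\sum_c(a(c)-1)=-2$. This gives $a(c_0)=0$, contrary to Proposition \ref{nonzero}.
\end{proof}

\begin{lemma}\label{lift}
Let $Z$ be as in Lemma \ref{curve} and let $v$ be an invariant rational vector field. Suppose that for each $T$-stable $E\supset Z$, some element of $v+F\otimes\ft$ is admissible along $E$. Then a single element is admissible along all of them.
\end{lemma}

\begin{proof}
For each point $c$ there is an element $v_c$ that works for all $E\supset Z$ over $c$. Indeed, if there are several such $E$, one lies in $D_Y$ by Lemma \ref{sep}, and a field logarithmic along that one is logarithmic along all of them. This settles case (i).

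In case (ii) we can take $v_c=v$ for almost all $c$. Since $H^1(C,\OO_C)=0$, there is a $w\in F\otimes\ft$ with $v+w-v_c\in\OO_{C,c}\otimes\ft$ for all $c$. Then $v+w$ works.
\end{proof}

\begin{proposition}\label{field}
Let $\Sigma\subset\{f=0\}\subset Y$ be irreducible and $T$-stable. There is an invariant vector field $v$, admissible near the generic point of $\Sigma$, with the following properties.
\begin{enumerate}
\item The function $\dv_\omega v$ is not identically zero on $\Sigma$.
\item If $v$ is tangent to $\Sigma$, then it can be changed, keeping admissibility and divergence, so that it vanishes on $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $K(\Sigma)^T$ is transcendental over $K$, we apply Lemma \ref{curve} to $Z=\Sigma$. Then $K(\Sigma)^T$ is algebraic over $K(z)$, and we will construct $v$ with $v(z)=0$. So in all cases, if $v$ is tangent to $\Sigma$, then $v|_\Sigma$ kills $K(\Sigma)^T$. It is therefore induced by an element of $K(\Sigma)^T\otimes\ft$, and subtracting a lift of this element gives (2). It remains to construct $v$ satisfying (1).

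\smallskip
\emph{Case 1: $K(\Sigma)^T$ is transcendental over $K$.} In case (i), take $v=u\partial_u$ with $u$ a uniformizer at $c$. It is logarithmic along all $T$-stable $E\supset\Sigma$. Its divergence lies in $\OO_{C,c}$ and has residue $a(c)\ne0$.

In case (ii), choose a coordinate $u$ on $C_{\bar k}$ such that the special points lie in $\{0,\infty\}$ and $0$ is a boundary point. Up to a constant in $\bar k$ we have $\omega_F=u^a\dlog u\wedge dz$, with $a=a(0)\ne0$. Averaging the Galois conjugates of $a^{-1}u\partial_u$ gives a regular vector field $\bar v$ on $C$. It vanishes at the special points and has divergence $1$.

The field $\bar v$ is logarithmic along the divisors over special points. For any other $E\supset\Sigma$ we have $m_E=1$. If $u'$ is a uniformizer at $c(E)$, then $u'$, $z$ and the $t_i(u')^{-\ord_Et_i}$ are \'etale coordinates at the generic point of $E$. Extending $\bar v$ in these coordinates gives an element of $\bar v+F\otimes\ft$ that is regular along $E$. Lemma \ref{lift} now provides $v$.

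\smallskip
\emph{Case 2: $K(\Sigma)^T$ is algebraic over $K$.} Let $Y'$ be a $T$-stable affine open set meeting $\Sigma$, and let $W'=\rho^{-1}(Y')$. Put $s=0$. We define the degree of an $M$-valued form $\eta$ to be that of $\mu\eta$.

Evaluate Proposition \ref{exact} at $\varphi=1$ and take the part of degree zero. We obtain an invariant $\beta\in b(0)+fR$ such that $\beta\,dx$ is a coboundary in the degree zero \v Cech--de Rham complex of $\Omega^\bullet(\log D)\otimes M$, for a $T$-stable affine cover $\{W_i\}$ of $W'$.

Let $\iota$ be the successive contraction with a basis of $\ft$. It preserves logarithmic forms and lowers the form degree by $n-2$. On forms of degree zero it commutes with $\nabla$ up to sign, by Cartan's formula. Applying $\iota$, we find one-forms $\eta_i$ on $W_i$, killed by contraction with $\ft$, and a \v Cech cocycle $(h_{ij})$ with values in $M$, all of degree zero, such that
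\[
\nabla\eta_i=\iota(\beta\,dx),\qquad\eta_i-\eta_j=\nabla h_{ij}.
\]
By Lemma \ref{H1}, $h_{ij}=h_i-h_j$ with the $h_i$ of degree zero. The forms $\eta_i-\nabla h_i$ glue to a section $\eta$ of $\Omega^1(\log D)\otimes M$ on $W'$, which is killed by contraction with $\ft$. So there is an invariant rational vector field $v_0$ with $\iota(\iota_{v_0}dx)=\pm\eta$, unique modulo $F\otimes\ft$ once the sign is fixed. For the right sign, $\dv_\omega v_0=\beta$.

Let $N\subset Y'$ be the set of points near which no element of $v_0+K(Y)\otimes\ft$ is admissible. It is closed and $T$-stable. We claim that it has codimension at least three. Let $Z\subset Y'$ be irreducible and $T$-stable, of codimension one or two.

Suppose first that $T$ has finite stabilizers at the general point of $Z$, as is the case for divisors. Then there are $n-2$ homogeneous units at $Z$ with independent degrees. Their logarithmic differentials split $\OO\otimes\ft$ off the sheaf of admissible fields. Recall that $dx$ generates $\Omega^n(\log D)\otimes M$ along every divisor of $Y$, and that $\eta$ is regular. So the element of $v_0+F\otimes\ft$ that kills these units is admissible along all divisors through $Z$. Hence $Z\not\subset N$.

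Otherwise $Z$ has dimension $n-2$ and its orbits have smaller dimension, so $K(Z)^T$ is transcendental. If $Z\subset D_Y$, the previous paragraph and Lemma \ref{lift} give $Z\not\subset N$. Suppose that $Z$ meets $U^\circ$. No divisor has an infinite generic stabilizer, so $Z=\{x_i=x_j=0\}$ for some $i\ne j$. A one-parameter group fixing $Z$ has weight zero on $\mu$ and on the other coordinates. As $\omega$ has degree zero, its weights on $x_i$ and $x_j$ are opposite. So $x_i,x_j$ are twins, which is excluded. This proves the claim.

A basis of $\ft$ gives independent vector fields in codimension one. So on $Y'\setminus N$ the admissible elements of $v_0+K(Y)\otimes\ft$ form a torsor under $\OO\otimes\ft$. Since $Y'$ is affine and Cohen--Macaulay, $H^1(Y'\setminus N,\OO)=0$, and the torsor has a section. Its invariant part $v$ is admissible on $Y'$ and lies in $v_0+F\otimes\ft$. On $\Sigma$ we have $\dv_\omega v=\beta=b(0)\ne0$.
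\end{proof}

\section{The Strong Monodromy Conjecture}

\begin{theorem}\label{main}
Let $\I$ be a nonzero ideal of complexity at most two in $n\geq2$ variables.
\begin{enumerate}
\item Suppose that $\I$ is defined over a $p$-adic field. Then the real part of every pole of $Z_{\I,\Phi}(s)$ is a root of $b_{\I,x}(s)$ for some $x$ in the support of $\Phi$. If $\I=(f)$, the same holds when the integrand is twisted by a unitary character of $K^*$ evaluated at $f$.
\item Suppose that $\I$ is defined over $\C$. Then every pole $\sigma$ of $Z_{top,\I}(s)$ is a root of $b_{\I,0}(s)$. In particular $e^{2\pi i\sigma}$ is an eigenvalue of Verdier monodromy.
\end{enumerate}
\end{theorem}

The proof is an induction that requires a larger class of integrals. Given a chart, fix finitely many units $h_j$ of $K[U^\circ]$, including $f$, and continuous unitary characters $\varkappa_j$ of $K^*$. A \emph{test factor} $w$ is the product of $\prod_j\varkappa_j(h_j)$ and a polynomial in the $p$-adic valuations $\ord h_j$. For $V=B$ or $V=Y$, and $O\subset V(K)$ compact and open, put
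\[
Z(O,w;s)=\int_{O\cap U^\circ(K)}w\,|f|^s\,|\omega| .
\]
Computing on $W(K)$, where all data are locally monomial, one sees that this converges for $\operatorname{Re}s\gg0$ and is rational in $q^{-s}$. We call it \emph{regular} if it has no pole on the line $\operatorname{Re}s=0$. The chart is \emph{regular} if all these integrals on $B$ are regular, for all choices of the $h_j$ and $\varkappa_j$.

For fixed $h_j$ and $\varkappa_j$ we define the \emph{polar set} $\Pi\subset V(K)$. A point lies outside $\Pi$ if $Z(O,w;s)$ is regular for all $w$ and all $O$ in some neighbourhood of the point. The set $\Pi$ is closed, stable under $T(K)$, and contained in $\{f=0\}$. Modulo regular functions, $Z(O,w;s)$ depends only on $w$ and $O\cap\Pi$.

\begin{lemma}\label{scale}
Let $g$ be a germ of homeomorphism of $(V(K),y)$ that is analytic on $U^\circ(K)$ and fixes $\Pi$ pointwise. Suppose that the functions $g^*h_j/h_j$ and $|g^*\omega|/|\omega|$ extend continuously to $y$ with nonzero values, and that the last value is not $1$. Then $y\notin\Pi$.
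\end{lemma}

\begin{proof}
For $O$ close to $y$, a change of variables gives
\[
Z(gO,w;s)=c_1c_2^{\,s}\,\big(Z(O,w;s)+Z(O,w';s)\big).
\]
Here $|c_1|\ne1$, $c_2>0$, and the polynomial in $w'$ has lower degree than that in $w$. Since $gO\cap\Pi=O\cap\Pi$, the left side equals $Z(O,w;s)$ up to a regular function. The factor $1-c_1c_2^s$ has no zero with $\operatorname{Re}s=0$. We conclude by induction on the degree.
\end{proof}

The flow of a vector field exists only for small time, and then it preserves $|\omega|$. The next lemma produces an automorphism that does not.

\begin{lemma}\label{auto}
Let $\Sigma\subset Y$ be a closed subvariety and $y\in\Sigma(K)$. Let $v$ be admissible near $y$ and zero on $\Sigma$, with $(\dv_\omega v)(y)\ne0$. Then the $K$-analytic germ $(Y,y)$ has an automorphism $g$ fixing $\Sigma$ pointwise, such that the $g^*h_j/h_j$ are units and $|g^*\omega|/|\omega|$ is a constant different from $1$ near $y$.
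\end{lemma}

\begin{proof}
Let $(\hat\OO,\fm)$ be the completed local ring at $y$; it is normal. Let $G$ be the group of its automorphisms that preserve the ideal of each component of $D_Y$ and induce the identity modulo the ideal of $\Sigma$. It is the inverse limit of its images $G_j$ in $\mathrm{Aut}(\hat\OO/\fm^j)$, which are linear algebraic groups. For $j\ge2$ the maps $G_{j+1}\to G_j$ are onto with unipotent kernel, so $G(K)\to G_j(K)$ is onto. The field $v$ lies in the Lie algebra of $G$.

Let $\varpi=\omega^{\otimes l}$ be a single-valued power of $\omega$. For $g\in G$ the quotients $g^*\varpi/\varpi$ and $g^*h_j/h_j$ have trivial divisor, so they are units. Thus $\Lambda(g)=(g^*\varpi/\varpi)(y)$ is a character of $G$.

This character is algebraic. Indeed, for a high power $h$ of $fx_\Delta$, the form $h\varpi$ lies in the finite $\hat\OO$-module $\mathcal F$ obtained by completing $(\Omega^n_Y)^{\otimes l}/\text{torsion}$. By the Artin--Rees lemma, the lines $\hat\OO h\varpi/\fm h\varpi$ and $\hat\OO h/\fm h$ are $G$-stable subquotients of $\mathcal F/\fm^j\mathcal F$ and $\hat\OO/\fm^j$ for large $j$. The character $\Lambda$ is the ratio of their characters. So it is an algebraic character of some $G_j$, and $d\Lambda(v)=l\,(\dv_\omega v)(y)\ne0$.

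Hence $\Lambda$ is nontrivial on some cocharacter of $G_j$ defined over $K$, and there is a $g\in G(K)$ with $|\Lambda(g)|\ne1$. The conditions defining $G$ are polynomial equations in the components of $g$ and auxiliary power series. By Artin's approximation theorem \cite[Theorem 1.2]{Ar}, we may replace $g$ by a convergent solution with the same image in $G_j$.
\end{proof}

\begin{proposition}\label{regular}
Every chart satisfying \textup{(E)} is regular.
\end{proposition}

\begin{proof}
We use induction on $n$. Let $B^0$ be the union of those $B_g$ for which all $B_{gg'}$ are regular, with $g,g'$ homogeneous. By partitioning the domain of integration, we see that any $B_g\subset B^0$ is regular.

Suppose that $B^0\neq B$, and let $\Sigma$ be a component of the complement. After inverting a homogeneous function that is not identically zero on $\Sigma$, we may assume:
\begin{enumerate}
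\item[(a)] every $B_g$ disjoint from $\Sigma$ is regular;
\item[(b)] $R$ has a finite set of homogeneous generators, including the $x_i$, each of which is invertible or vanishes on $\Sigma$.
\end{enumerate}
We will show that (a) and (b) imply that $B$ is regular. Both conditions pass to every $B_g$ that meets $\Sigma$, so this contradicts the choice of $\Sigma$.

By (a), the polar set in $B(K)$ lies in $\Sigma$. Let $T_\Sigma$ be the largest subtorus of $T$ fixing the invertible generators. It acts trivially on $\Sigma$.

\smallskip
\emph{Case 1: the degree of $\omega$ is nontrivial on $T_\Sigma$.} Lemma \ref{scale}, applied to a suitable $g\in T_\Sigma(K)$, shows that the polar set is empty.

\smallskip
\emph{Case 2: there are twins $x_i,x_j$.} This cannot occur for $n=2$. We use the notation of Lemma \ref{twins}, and write $\mathrm{pr}:B\to B_1$ for the quotient map. The generators of nonzero $\lambda$-weight are not invertible, so they vanish on $\Sigma$. Hence $\mathrm{pr}|_\Sigma$ is a closed embedding.

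Let $e_+$ be the minimum of $\lfloor\ord(g)/d\rfloor$ over the generators $g$ of positive $\lambda$-weight $d$. Define $e_-$ in the same way from the generators of negative weight $-d$. The element $\lambda(\tau)$ adds $\pm\ord\tau$ to $e_\pm$.

Given a compact open subset of $\Sigma(K)$, choose a compact open $O_1\subset B_1(K)$ that cuts it out. The invariant products of powers of a positive and a negative generator vanish on $\Sigma$. So we can shrink $O_1$ until $e_++e_-\ge0$ on $\mathrm{pr}^{-1}(O_1)$. The set
\[
O=\mathrm{pr}^{-1}(O_1)\cap\{e_+\ge0,\ e_-\ge0\}
\]
is compact and open, and it meets $\Sigma(K)$ in the given subset. It thus suffices to treat $O$.

Where $u\neq0$ we have $|\omega|=|\dlog x_i|\,|\omega_1|$, and $w$ and $f$ are $\lambda$-invariant. A fibre of $O$ over a point of $O_1$ with $uf\ne0$ consists of $1+e_++e_-$ level sets of $e_+$, each of measure $1-q^{-1}$. Write
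\[
e_++e_-=\ord u+(e_+-\ord x_i)+(e_--\ord x_j),
\]
where each of the three terms is $\lambda$-invariant. With $O_\pm=O\cap\{e_\pm=0\}$ we obtain
\begin{align*}
Z(O,w;s)={}&(1-q^{-1})\,Z\big(O_1,(1+\ord u)w;s\big)\\
&-Z(O_+,w\ord x_i;s)-Z(O_-,w\ord x_j;s).
\end{align*}
The first integral is on the chart $B_1$, where $u$ is a unit outside $\Delta_1$. It is regular by Lemma \ref{twins} and the induction hypothesis. The set $O_+$ is covered by the charts $B_g$ with $g$ a generator of positive $\lambda$-weight. These are disjoint from $\Sigma$, and $x_i$ divides $g$ in $K[U]$. So $w\ord x_i$ is a test factor on them, and the second integral is regular by (a). The third is treated in the same way.

\smallskip
\emph{Case 3: there are no twins, and the degree of $\omega$ is trivial on $T_\Sigma$.} Multiply $\omega$ by rational powers of invertible generators to make its degree zero. This preserves (E), and it changes $|\omega|$ by a locally constant factor on $B(K)$. Now \S4 applies.

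Since $Y(K)\to B(K)$ is proper, it suffices to show that the polar set $\Pi\subset Y(K)$ is empty. If it is not, let $\Sigma'$ be a component of its Zariski closure. It is $T$-stable and lies in $\{f=0\}$. Take $v$ from Proposition \ref{field} for $\Sigma'$.

Near a point where $v$ is admissible, its flow for small time multiplies $\omega$ and the $h_j$ by functions close to $1$. So the flow preserves all integrands, and hence $\Pi$. Since $\Pi\cap\Sigma'$ is Zariski dense in $\Sigma'$, the field $v$ is tangent to $\Sigma'$. By Proposition \ref{field}(2) we may assume that it vanishes on $\Sigma'$.

Choose $y\in\Pi\cap\Sigma'$, on no other component of the closure of $\Pi$, at which $v$ is admissible and has nonzero divergence. Lemmas \ref{auto} and \ref{scale} give $y\notin\Pi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) The real parts of the poles are rational. Let $\sigma\in\Q$ be a root of no $b_{\I,x}$ with $x$ in the support of $\Phi$. The set of points where $\sigma$ is not a local root is Zariski open and $T$-stable. Decomposing $\Phi$, we may assume that it is the characteristic function of a compact open subset of $X(K)$, with $X$ as in Lemma \ref{start}.

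Choose nonzero homogeneous generators $f_j$ of $\I$. Partition the domain according to the first index $j$ for which $|f_j|$ is maximal. Up to measure zero, the $j$-th piece is a compact open set in the chart of Lemma \ref{start} with $f=f_j$. On this chart the maximum of the absolute values of any generators of $\I$ is $|f_j|$ times a positive locally constant function. So $Z_{\I,\Phi}(s+\sigma)$ is a finite sum of terms $c^{s+\sigma}Z(O,1;s)$, which are regular by Proposition \ref{regular}. A twist by a character is a test factor.

(2) We use the specialization argument of \cite{DL}. Spread out $\I$ and its principalization over a finitely generated ring that is smooth over $\Z$. A sufficiently general closed point, with residue field $\mathbb F_q$, lifts to an embedding of this ring in the Witt vectors of $\mathbb F_q$, for which the principalization has good reduction.

Pass to the unramified extension of degree $e$ and put $y=q^e$. Let $\Phi$ be the characteristic function of the residue class of the origin. Denef's formula \cite{De,VZ} reads
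\[
y^nZ_{\I,\Phi}(s)=\sum_{I\subset J}c_I(e)\prod_{i\in I}\frac{y-1}{y^{\nu_i+sN_i}-1},
\]
where $c_I(e)$ counts the $\mathbb F_{q^e}$-points of $E_I^\circ\cap\psi^{-1}\{0\}$.

Let $\sigma\in\frac1d\Z$ be a pole of $Z_{top,\I}$, and substitute $s=\sigma+\varepsilon(y-1)/\log y$. The Laurent coefficients in $\varepsilon$ of each factor in the product are rational functions of $y^{1/d}$ over $\Q$, regular at $y^{1/d}=1$. At that value the factor becomes $1/(\nu_i+(\sigma+\varepsilon)N_i)$.

Take a prime $\ell\nmid q$ and let $e=e_0\ell^k$, with $e_0$ sufficiently divisible and $k\to\infty$. Then $y^{1/d}\to1$ in $\Q_\ell$. By the trace formula, $c_I(e)\to\chi(E_I^\circ\cap\psi^{-1}\{0\})$ in $\Q_\ell$. So the Laurent coefficients of the sum converge $\ell$-adically to those of $Z_{top,\I}(\sigma+\varepsilon)$. For large $k$, the number $\sigma$ is therefore a pole of $Z_{\I,\Phi}$.

If $b_{\I,0}(\sigma)\ne0$, there is a polynomial $g$ with $g(0)=1$ such that $\sigma$ is not a root on $\{g\neq0\}$. We may include the coefficients of $g$ in the ring chosen above. Then $g$ has no zero on the support of $\Phi$, which contradicts (1). The last assertion follows from \cite[Corollary 2.8]{BMS}.
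\end{proof}

For a tuple $\mathbf f=(f_1,\dots,f_r)$, the multivariable zeta function $Z_{top,\mathbf f}$ is defined on a principalization of $f_1\cdots f_r$, with denominators $\nu_i+\sum_js_j\ord_{E_i}f_j$. The local Bernstein--Sato ideal $B_{\mathbf f,0}$ consists of the polynomials $b$ such that, near $0$,
\[
b(s_1,\dots,s_r)\prod_jf_j^{s_j}\in\DD[s_1,\dots,s_r]\prod_jf_j^{s_j+1}.
\]
The next statement was conjectured for all tuples in \cite{Bu}, and proved for $n=2$ in \cite{Ta}.

\begin{theorem}\label{tuples}
Let $f_1,\dots,f_r\in\C[x_1,\dots,x_n]$ be nonzero and semi-invariant under a subtorus of $\Gm^n$ of dimension $n-2$. Then the polar locus of $Z_{top,\mathbf f}$ is contained in the zero locus of $B_{\mathbf f,0}$.
\end{theorem}

\begin{proof}
Otherwise choose a general rational point $(\sigma_j)$ on a polar hyperplane, outside that zero locus. Then $Z_{top,\mathbf f}(\sigma_1+s,\dots,\sigma_r+s)$ has a pole at $s=0$.

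As before, a functional equation with $b(\sigma_1,\dots,\sigma_r)\ne0$ holds on a neighbourhood $X=\{g\ne0\}$ of the origin, with $g$ homogeneous. Put $s_j=\sigma_j+s$ and transpose. This gives (E) for the chart $B=X$, $f=\prod f_j$, $\Delta=\emptyset$, $\omega=\prod f_j^{\sigma_j}dx$. The specialization argument above, with $\nu_i$ replaced by $\nu_i+\sum_j\sigma_j\ord_{E_i}f_j$, now contradicts Proposition \ref{regular}.
\end{proof}

\section{Some examples}

(1) Besides ideals in two variables and monomial ideals, Theorem \ref{main} applies to:
\begin{itemize}
\item all weighted homogeneous ideals in three variables;
\item all bihomogeneous ideals of $\C[x_1,x_2;x_3,x_4]$, for instance the equation of an arbitrary curve in $\mathbb P^1\times\mathbb P^1$;
\item all polynomials, in any number of variables, whose Newton polytope has dimension at most two;
\item all ideals $\sum_cJ_c\,z^c\subset\C[x,y,z_1,\dots,z_m]$, with arbitrary ideals $J_c\subset\C[x,y]$.
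\end{itemize}

\medskip
(2) Let $f=x_1x_2-x_3x_4$, and choose $T$ so that $x_1,x_2$ are twins. Here $b_f(s)=(s+1)(s+2)$. Over the unit polydisc,
\[
\int|f|^s|dx|=(1-q^{-1})\int(1+\ord u)\,|u-x_3x_4|^s\,|du\,dx_3\,dx_4|,
\]
and both sides equal
\[
\frac{(1-q^{-1})(1-q^{-2})}{(1-q^{-1-s})(1-q^{-2-s})}.
\]
The polynomial $u-x_3x_4$ is smooth, so the pole $-2$ comes entirely from the factor $\ord u$. This is why the induction has to keep track of both the test factors and the divisor $\Delta$.

\begin{remark}
The results of \S3 do not use the dimension of $T$. The bound on the complexity enters in \S4. There, contraction with $\ft$ leaves only forms of degree at most two, and Lemma \ref{H1} removes the only obstruction to gluing primitives. In complexity three a further obstruction lies in $R^1\rho_*(\Omega^1_W(\log D)\otimes M)$, and we are not able to control it.
\end{remark}

{\footnotesize
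\begin{thebibliography}{99}
\bibitem{AMPW} D. Arapura, K. Matsuki, D. Patel, J. W\l odarczyk, \emph{A Kawamata--Viehweg type formulation of the logarithmic Akizuki--Nakano vanishing theorem}, arXiv:1806.01137.
\bibitem{ACLM} E. Artal Bartolo, P. Cassou-Nogu\`es, I. Luengo, A. Melle Hern\'andez, \emph{Monodromy conjecture for some surface singularities}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem{Ar} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).
\bibitem{BV} D. Bath, W. Veys, \emph{The Strong Monodromy Conjecture for a class of homogeneous polynomials in three variables}, arXiv:2602.20922.
\bibitem{BM} E. Bierstone, P. Milman, \emph{Resolution except for minimal singularities I}, Adv. Math. 231 (2012).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
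\bibitem{Bl} G. Blanco, \emph{Topological roots of the Bernstein--Sato polynomial of plane curves}, arXiv:2406.09034.
\bibitem{Bu} N. Budur, \emph{Bernstein--Sato ideals and local systems}, arXiv:1209.3725.
\bibitem{BMS} N. Budur, M. Musta\c t\u a, M. Saito, \emph{Bernstein--Sato polynomials of arbitrary varieties}, Compos. Math. 142 (2006).
\bibitem{BSZ} N. Budur, Q. Shi, H. Zuo, \emph{The monodromy conjecture for remarkable poles}, arXiv:2611.30999.
\bibitem{DY} D. Davis, R. Yang, \emph{Multivariate V-filtrations and the Strong Monodromy Conjecture for hyperplane arrangements}, arXiv:2605.25314.
\bibitem{De} J. Denef, \emph{On the degree of Igusa's local zeta function}, Amer. J. Math. 109 (1987).
\bibitem{DL} J. Denef, F. Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. 5 (1992).
\bibitem{EV} H. Esnault, E. Viehweg, \emph{A remark on a non-vanishing theorem of P. Deligne and G. D. Mostow}, J. Reine Angew. Math. 381 (1987).
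\bibitem{Es} A. Esterov, \emph{The monodromy conjecture for high order poles, and norms of residue antiderivatives}, arXiv:2610.22111.
\bibitem{HTT} R. Hotta, K. Takeuchi, T. Tanisaki, \emph{D-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.
\bibitem{HMY} J. Howald, M. Musta\c t\u a, C. Yuen, \emph{On Igusa zeta functions of monomial ideals}, arXiv:math/0509243.
\bibitem{Ig} J. Igusa, \emph{Some results on $p$-adic complex powers}, Amer. J. Math. 106 (1984).
\bibitem{KSZ} T. Kimura, F. Sato, X.-W. Zhu, \emph{On the poles of $p$-adic complex powers and the $b$-functions of prehomogeneous vector spaces}, Amer. J. Math. 112 (1990).
\bibitem{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem{Lo} F. Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes de Bernstein}, Amer. J. Math. 110 (1988).
\bibitem{MVV} J. Mart\'in-Morales, W. Veys, L. Vos, \emph{The monodromy conjecture for a space monomial curve with a plane semigroup}, arXiv:1912.06005.
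\bibitem{Mu} M. Musta\c t\u a, \emph{Bernstein--Sato polynomials for general ideals vs.\ principal ideals}, arXiv:1906.03086.
\bibitem{RV} B. Rodrigues, W. Veys, \emph{Holomorphy of Igusa's and topological zeta functions for homogeneous polynomials}, Pacific J. Math. 201 (2001).
\bibitem{Sa} M. Saito, \emph{Strong monodromy conjecture for defining polynomials of projective hypersurfaces having only weighted homogeneous isolated singularities}, arXiv:2602.24153.
\bibitem{Ta} S. Tan, \emph{The Multivariable Strong Monodromy Conjecture for plane curves}, arXiv:2608.26087.
\bibitem{VV} L. Van Proeyen, W. Veys, \emph{The monodromy conjecture for zeta functions associated to ideals in dimension two}, arXiv:0910.2179.
\bibitem{Ve} W. Veys, \emph{Zeta functions for curves and log canonical models}, Proc. London Math. Soc. 74 (1997).
\bibitem{VZ} W. Veys, W. A. Z\'u\~niga-Galindo, \emph{Zeta functions for analytic mappings, log-principalization of ideals, and Newton polyhedra}, Trans. Amer. Math. Soc. 360 (2008).
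\end{thebibliography}
}

\end{document}
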